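\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\T}{\mathrm T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\cH}{\mathscr H}
\newcommand{\cK}{\mathscr K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Si}{S_{\rm imp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\sc Multichannel Kondo Model through Its Boundary Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study a spin $1/2$ coupled to $k$ channels of massless fermions by a weak antiferromagnetic exchange of finite range. We prove that the impurity entropy is monotone in the temperature up to a summable error, and that the low-energy states carry a representation of a current algebra. For every $k\ge2$ we deduce that the residual entropy equals $\log(2\cos\frac{\pi}{k+2})$ and that the finite-size spectrum converges to the non-Fermi liquid spectrum predicted by the Affleck--Ludwig fusion rule. For every $k\ge1$ we show that the spin is screened, and we compute the zero-temperature limit of the elastic scattering amplitude.
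\end{abstract}

\section{Kondo model}
\subsection{Introduction}

A two-level system coupled to a massless field is the simplest quantum system with an infrared problem. For the spin-boson model, Hirokawa, Hiroshima and L\H orinczi \cite{HHL} constructed the ground state under an infrared regularity condition, and asked what happens when the condition fails. The borderline case is the Ohmic one. There the model has a phase transition \cite{Sp,BHKP}, and a proof of the universal jump at the critical point was given recently in \cite{Bh}. These results rest on the description of the spin as a ferromagnetic Ising chain in imaginary time.

Much of the interest in the Ohmic spin-boson model comes from the fact that it is the bosonized form of the anisotropic Kondo model \cite{L+}. In this paper we study the isotropic Kondo Hamiltonian with $k$ channels,
\begin{equation}\label{ham}
H=H_0+\lambda\sum_{a=1}^3S^a s^a .
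\end{equation}
Here $S$ is the impurity spin, $H_0$ is the energy of a massless Fermi field, and $s$ is the spin of the field near the origin. The single commuting Bose field of \cite{HHL} is replaced by three non-commuting spin densities.

For $\lambda>0$ the effective coupling grows at low energy, so perturbation theory fails however small $\lambda$ is. Nozi\`eres and Blandin \cite{NB} predicted that for $k\ge2$ the ground state is not a Fermi liquid. Its best known signature is the irrational ``ground state degeneracy'' $2\cos\frac\pi{k+2}$, found by the Bethe ansatz for integrable regularizations \cite{AD,TW}. Affleck and Ludwig \cite{A,AL1,AL2,AL3} derived this number, the spectrum and the scattering amplitude from two hypotheses: the infrared limit is conformally invariant, and it is obtained from the free theory by fusion with spin $1/2$. Their predictions agree with numerical renormalization, but we know of no proof for a microscopic Hamiltonian. A rigorous analysis exists for a hierarchical one-channel model \cite{BGJ}.

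We prove these predictions for \eqref{ham} at every sufficiently small $\lambda>0$. The main results are the following.
\begin{enumerate}
\item[(1)] The impurity entropy $\Si(\beta)$ is non-increasing in the inverse temperature $\beta$ up to an error $O(\lambda\beta^{-1/2})$, and has a finite limit $\log g$ (Theorem \ref{gthm}).
\item[(2)] In the low-energy limit the spin is screened and a current algebra emerges (Theorem \ref{screen}).
\item[(3)] For $k\ge2$,
\[
\lim_{\beta\to\infty}\Si(\beta)=\log\Big(2\cos\frac{\pi}{k+2}\Big),
\]
and the rescaled spectrum on a large ring converges to the one given by the fusion rule (Theorem \ref{main}). In particular, the residual entropy of the two-channel model is $\frac12\log2$.
\item[(4)] For $k\ge1$ the Curie constant of the impurity tends to zero, and the elastic scattering amplitude tends to $\cos\frac{2\pi}{k+2}\big/\cos\frac{\pi}{k+2}$ (Corollary \ref{obs}). For $k=2$ this amplitude vanishes.
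\end{enumerate}
For $k=1$ our result on the entropy is incomplete. We obtain the predicted spectrum up to an overall multiplicity $g\in\{1,2\}$, and we do not exclude $g=2$.

Several ideas are taken from earlier work. The proof of (1) adapts the argument of Friedan and Konechny \cite{FK1} for the $g$-theorem to a Hamiltonian with a cutoff; the problem of a lower bound on the entropy was raised in \cite{FK2}. The dressed currents are those of Affleck \cite{A}. The positivity argument follows Lieb and Mattis \cite{LM,M}, and the use of modular transformations follows Cardy \cite{C}.

The step that replaces the renormalization group is in Section \ref{s42}. In any low-energy limit, the spin left at the impurity is a bounded operator obeying the $\mathfrak{su}(2)$ commutation relations. For $\lambda>0$ an elementary estimate shows that its norm is below $1/2$. Hence it is zero.

The rest of Section 1 defines the model and compares a ring with the infinite line. Section 2 identifies a ground state on the ring. Section 3 treats the entropy, and Section 4 the low-energy limit. Section 5 combines these results.

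\subsection{Definition}

Fix $k\ge1$ and a real even function $f\in C_c^\infty(-1,1)$ with $\int f=1$. On a ring of length $2\pi R$, $R\ge1$, consider the fermion fields
\[
\psi_\alpha(x)=(2\pi R)^{-1/2}\sum_{r\in\mathbb Z+1/2}c_{r\alpha}e^{irx/R},\qquad \alpha=(\sigma,i),\quad \sigma=\pm1,\quad 1\le i\le k .
\]
They act on the Fock space $\mathscr F$ over the Fermi sea $\Omega$, in which the modes $r<0$ are filled. The free Hamiltonian is $H_0=R^{-1}\sum r:\!c_{r\alpha}^*c_{r\alpha}\!:\ \ge0$. We write $\psi^\sharp_\alpha(u)=\int u\psi_\alpha^\sharp\,dx$, where $\psi^\sharp$ stands for $\psi$ or $\psi^*$. Put
\[
d_\alpha=\sqrt{2\pi}\,\psi_\alpha(f),\qquad s^a=\frac12\sum_{i,\sigma,\sigma'}d^*_{\sigma i}\,\boldsymbol\sigma^a_{\sigma\sigma'}\,d_{\sigma' i},\qquad V=\lambda\sum_aS^as^a ,
\]
where $\boldsymbol\sigma^a$ are the Pauli matrices and $S^a=\boldsymbol\sigma^a/2$ acts on $\mathbb C^2$. The Kondo Hamiltonian is $H=H_0+V$ on $\mathbb C^2\otimes\mathscr F$. The local density of states is $|\int e^{ipx}f(x)dx|^2$. It is particle-hole symmetric and equals $1$ at the Fermi level.

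Throughout, $|\lambda|\le1$ and $\beta\ge1$. Constants $C,c>0$ do not depend on $\lambda$, $\beta$ or $R$. We denote by $\mathfrak A$ the algebra of polynomials in $S^a$ and $\psi^\sharp_\alpha(u)$ with $u\in C_c^\infty(-1,1)$. Its elements are bounded operators on every ring.

Let $J_0^3$ be the third spin component of the field, and $N_i$ the particle number of channel $i$ relative to $\Omega$. For a \emph{twist} $Y=(\vartheta,\varphi_1,\dots,\varphi_k)\in\mathbb C^{k+1}$ put
\[
Y_0=\vartheta J_0^3+\sum_i\varphi_iN_i,\qquad \tilde Y_0=Y_0+\vartheta S^3,\qquad y_\alpha=\frac{\sigma\vartheta}2+\varphi_i .
\]
We call $Y$ \emph{admissible} if $|\operatorname{Re}y_\alpha|<\pi$ for all $\alpha$. In that case we define
\[
Z_R(\beta,Y)=\frac{\Tr_{\mathbb C^2\otimes\mathscr F}\,e^{i\tilde Y_0-\beta H}}{\Tr_{\mathscr F}\,e^{iY_0-\beta H_0}} .
\]
We will see that this has a limit $Z(\beta,Y)$ as $R\to\infty$. We omit $Y$ when $Y=0$. The impurity entropy and the impurity susceptibility are
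\[
\Si(\beta)=(1-\beta\partial_\beta)\log Z(\beta),\qquad
\chi_{\rm imp}(\beta)=-\beta\,\partial_\vartheta^2\log Z(\beta,Y)\big|_{Y=0}.
\]
For $\lambda=0$ they equal $\log2$ and $\beta/4$.

\subsection{A Dyson-type formula}

By H\"older's inequality for traces, an imaginary-time ordered Gibbs correlation of bounded operators is bounded by the product of their norms. Therefore the Dyson series in $V$ converge uniformly in $R$. By Wick's rule their terms converge as $R\to\infty$. This defines $Z(\beta)$ and the correlations $\la\T\,\cdot\,\ra$ on the line, which obey the same bound. The free correlations $\la\T\,\cdot\,\ra_0$ on the line have the propagator
\begin{equation}\label{prop}
\begin{aligned}
\la\T\,\psi_\alpha(x,\tau)\psi_\alpha^*(x',\tau')\ra_0&=\frac1\beta\sum_{\omega}e^{-i\omega(\tau-\tau')}C_\omega(x,x')=\frac{i}{2\beta\sinh(\pi(z-z')/\beta)},\\
C_\omega(x,x')&=i\sgn(\omega)\,1_{\{\omega(x-x')>0\}}\,e^{-\omega(x-x')}.
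\end{aligned}
\end{equation}
Here $z=x+i\tau$, and $\omega$ runs over the odd multiples of $\pi/\beta$.

Let $V_Y$ be obtained from $V-i\vartheta S^3/\beta$ by replacing $\psi_\alpha(f)$ with $\psi_\alpha(e^{-y_\alpha x/\beta}f)$ and $\psi^*_\alpha(f)$ with $\psi^*_\alpha(e^{y_\alpha x/\beta}f)$. Define $Z(\beta,Y)$ as the Dyson series on the line with interaction $V_Y$. It is entire in $Y$. On compact sets of twists $\|V_Y-V\|\le C/\beta$, and so
\begin{equation}\label{entire}
|Z(\beta,Y)|\le CZ(\beta).
\end{equation}

We also need an observable that correlates the field on the two sides of the impurity. Let $u_\omega$ be $\beta^{-1/2}$ times the indicator function of $\sgn(\omega)[1,1+\beta]$, and put $\nu_\omega=\int u_\omega e^{-\omega x}dx$. Define
\[
B_{\omega\alpha}=\frac{1}{i\sgn(\omega)\nu_\omega^2\,\beta}\int_0^\beta\!\!\int_0^\beta e^{i\omega(\tau-\tau')}\,\psi_\alpha(u_\omega)(\tau)\,\psi^*_\alpha(u_{-\omega})(\tau')\,d\tau\, d\tau' .
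\]
The normalization is such that $\la\T B_{\omega\alpha}\ra_0=1$. The \emph{elastic scattering amplitude} at the lowest Matsubara frequency is
\[
\Gamma(\beta)=\la\T B_{\pm\pi/\beta,\alpha}\ra .
\]
By spin, channel and particle-hole symmetry it does not depend on $\alpha$ or on the sign.

\begin{lemma}\label{sew}
Let $Y$ range over a compact set of admissible twists. There are constants $K,C,c$ such that for $R\ge K\beta$
\begin{equation}\label{sew1}
|Z_R(\beta,Y)-Z(\beta,Y)|\le Ce^{-cR/\beta}Z(\beta).
\end{equation}
Moreover, with $t=e^{-2\pi^2R/\beta}$,
\begin{equation}\label{sew2}
(1+t)^{4k}Z_R(\beta)/Z(\beta)=1+4k\,\Gamma(\beta)\,t+O(t^2).
\end{equation}
\end{lemma}

\begin{proof}
The twist adds $-i\vartheta S^3/\beta$ to $V$, and it replaces $\omega$ by $\omega+y_\alpha/\beta$ in the propagator. Since $Y$ is admissible, the real part of the frequency keeps its sign. Summing over images, the twisted propagator on the ring is, for $|x|,|x'|\le1$,
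\[
e^{-y_\alpha(x-x')/\beta}\Big(C_\omega(x,x')-i\sgn(\omega)\frac{t_{\omega\alpha}}{1+t_{\omega\alpha}}e^{-\omega(x-x')}\Big),\qquad
t_{\omega\alpha}=e^{-2\pi R\sgn(\omega)(\omega+y_\alpha/\beta)} .
\]
The prefactor is absorbed by passing to $V_Y$.

Now insert $1+t_{\omega\alpha}B_{\omega\alpha}$ into a free correlation on the line. By the Schur complement formula, this multiplies the Wick determinant by $1+t_{\omega\alpha}$ and adds to $C_\omega$, in the component $\alpha$, the kernel
\[
-\frac{t_{\omega\alpha}}{1+t_{\omega\alpha}}\,\frac{C_\omega(x,u_{-\omega})C_\omega(u_\omega,x')}{C_\omega(u_\omega,u_{-\omega})}
=-i\sgn(\omega)\frac{t_{\omega\alpha}}{1+t_{\omega\alpha}}e^{-\omega(x-x')} .
\]
This is exactly the correction found above. Comparing Dyson series we get
\begin{equation}\label{sew3}
Z_R(\beta,Y)\prod_{\omega,\alpha}(1+t_{\omega\alpha})=Z(\beta)\Big\la\T\, e^{-\int_0^\beta(V_Y-V)(\tau)d\tau}\prod_{\omega,\alpha}(1+t_{\omega\alpha}B_{\omega\alpha})\Big\ra .
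\end{equation}
In the H\"older bound, each $B_{\omega\alpha}$ contributes at most $\beta\nu_\omega^{-2}\le2(\beta\omega)^2e^{2|\omega|}$. Also $|t_{\omega\alpha}|\le e^{-c'R|\omega|}$ with some $c'>0$. For $K$ large it follows that $\sum_{\omega,\alpha}|t_{\omega\alpha}|\beta\nu_\omega^{-2}\le Ce^{-cR/\beta}$. This justifies the infinite product by dominated convergence, and gives \eqref{sew1}. For $Y=0$, the $4k$ factors with $|\omega|=\pi/\beta$ have $t_{\omega\alpha}=t$ and the others contribute $O(t^3)$. This gives \eqref{sew2}.
\end{proof}

\subsection{Spin and flavor symmetry}

The $4k$ fields $\psi_\alpha,\psi_\alpha^*$ form the representation $\mathbb C^2\otimes\mathbb C^{2k}$ of $\mathfrak g=\mathfrak{su}(2)\oplus\mathfrak{sp}(k)$. The flavor algebra $\mathfrak{sp}(k)$ has Cartan generators $N_1,\dots,N_k$. We take the elements $X\in\mathfrak g$ to be self-adjoint and extend all formulas linearly. The Fourier modes $X_n$ of the currents satisfy $X_n^*=X_{-n}$ and
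\begin{equation}\label{km}
[X_m,X'_n]=[X,X']_{m+n}+m\,(X,X')\,\delta_{m+n,0},\qquad [RH_0,X_n]=-nX_n,
\end{equation}
\begin{equation}\label{loc}
[X_n,\psi_\alpha^\sharp(u)]=[X_0,\psi_\alpha^\sharp(e^{-inx/R}u)].
\end{equation}
The invariant form $(\cdot,\cdot)$ has level $k$ on $\mathfrak{su}(2)$ and level $1$ on $\mathfrak{sp}(k)$.

Let $X_{\rm imp}$ be the action of $X$ on the impurity, which is zero for flavor generators. The \emph{dressed currents}
\[
\tilde X_n=X_n+X_{\rm imp}
\]
obey the first relation in \eqref{km}. Since $f$ is real, the operators $s^a$ are flavor invariant, and $[H,\tilde X_0]=0$.

We use the following standard facts. See \cite[Chapters 10--13]{K} for (a) and (c), and \cite{Ha} for (b).

\begin{enumerate}
\item[(a)] At these levels the unitary highest weight modules are $\cH_j\otimes\cH'_l$ with $j,l\in\{0,\frac12,\dots,\frac k2\}$. The lowest energy subspace of $\cH_j$ has spin $j$, and that of $\cH_l'$ has highest weight $e_1+\dots+e_{2l}$. On their tensor product, the Sugawara energy $\sL$ takes the value $h_j+h_l'$, where
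\[
h_j=\frac{j(j+1)}{k+2},\qquad h_l'=l-h_l .
\]
Both $h_j$ and $h_j'$ are strictly increasing in $j$. Suppose a unitary module has an energy operator that is bounded below, has discrete spectrum, and satisfies the second relation in \eqref{km}. Then it is a direct sum of these modules, and its energy operator differs from $\sL$ by an operator commuting with the currents.

\item[(b)] $\mathscr F=\bigoplus_j\cH_j\otimes\cH_j'$ and $RH_0=\sL$.

\item[(c)] For $\xi>0$ and real $Y$ put $\tilde\xi=4\pi^2/\xi$ and
\[
\chi_{jl}=\Tr_{\cH_j\otimes\cH'_l}e^{iY_0-\xi\sL},\qquad \tilde\chi_{jl}=\Tr_{\cH_j\otimes\cH'_l}e^{-\tilde\xi(\sL-Y_0/2\pi)} .
\]
There is a factor $P(\xi,Y)>0$, independent of $j$ and $l$, such that
\begin{equation}\label{mod}
\chi_{jl}=P\sum_{j',l'}U_{jj'}U_{ll'}\tilde\chi_{j'l'},\qquad U_{jl}=\sqrt{\frac2{k+2}}\,\sin\frac{\pi(2j+1)(2l+1)}{k+2}.
\end{equation}
\end{enumerate}
The matrix $U$ is symmetric and $U^2=1$. The same matrix appears for spin and flavor because the characters are linearly independent and, by (b), $\sum_j\chi_{jj}$ is a product of Jacobi theta functions, which transforms into itself. We write
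\[
\cZ_0(\xi,Y)=\sum_j\chi_{jj}=P\sum_j\tilde\chi_{jj},\qquad D_l=\frac{U_{l0}}{U_{00}}\ge1,\qquad D_{1/2}=2\cos\frac\pi{k+2}.
\]

\section{Ground state on a ring}

\begin{proposition}\label{pf}
Let $\lambda>0$. On the subspace of integer total spin, the lowest eigenvalue of $H$ is attained on a multiplet of spin $0$ and flavor representation $\mathbb C^{2k}$.
\end{proposition}

\begin{proof}
Integer total spin means that $\sum_iN_i$ is odd. Every $\mathfrak g$-multiplet in this subspace therefore meets the sector
\[
J_0^3+S^3=0,\qquad (N_1,\dots,N_k)=(1,0,\dots,0).
\]
It suffices to find the lowest state in this sector.

Approximate $d_\alpha$ in norm by $R^{-1/2}\sum_{|r|<M}f_rc_{r\alpha}$, with real nonzero coefficients $f_r=f_{-r}$. This preserves the symmetry, and the assertion is stable under norm limits of $V$. For large $M$ the free modes $|r|>M$ are not excited in the lowest state, so we may discard them.

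The vector $(f_r)$ is cyclic for multiplication by $r$. Gram--Schmidt orthogonalization therefore turns each channel into an open chain of $2M$ sites with strictly negative nearest neighbor hopping. The impurity couples to the first site.

Use the occupation basis in which, within each channel, the up-spin creation operators stand to the left of the down-spin ones, each group in increasing order. The hopping has nonpositive off-diagonal entries. Let $n_i$ be the number of up-spin particles in channel $i$. The spin flip that raises $n_i$ by one has sign $(-1)^{n_i}$. After multiplying the basis vectors by $\prod_i(-1)^{n_i(n_i+1)/2}$, all off-diagonal entries of $H$ are nonpositive. Hopping connects all configurations with given particle numbers, and spin flips connect the different values of $(S^3,n_1,\dots,n_k)$ in the sector. By the Perron--Frobenius theorem the lowest state of the sector is unique and strictly positive.

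Consider
\[
\Phi_\pm=|\pm\ra\otimes c^*_{1/2,(\mp,1)}\Omega .
\]
Each of these vectors is the ground state of $H_0$ for its impurity spin and particle numbers, so it is a multiple of a nonnegative vector. We have $\la\Phi_+,V\Phi_-\ra=\lambda f_{1/2}^2/2R>0$, whereas the off-diagonal entries of $V$ are nonpositive. Thus $\Phi_+-\Phi_-$ is a multiple of a nonnegative vector, and it overlaps with the lowest state. It has spin $0$ and lies in the flavor representation $\mathbb C^{2k}$. By uniqueness, the same is true of the lowest state.
\end{proof}

\section{Impurity entropy}
\subsection{A Ward identity}

In this section we work on the line. For a smooth real function $v$, define a derivation of $\mathfrak A$ by
\[
\delta_v\psi^\sharp_\alpha(u)=\psi_\alpha^\sharp\big(vu'+\tfrac12v'u\big),\qquad \delta_vS^a=0 .
\]
Then $\delta_1=i[H_0,\cdot\,]$ and $[\delta_v,\delta_w]=\delta_{vw'-v'w}$. Put $\kappa=2\pi/\beta$, and for even $A,B\in\mathfrak A$ and $\omega\in\{0,\kappa\}$ define
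\[
(B,A)_\omega=\int_0^\beta e^{i\omega\tau}\big(\la B(\tau)A\ra-\la B\ra\la A\ra\big)d\tau .
\]
Finally, let
\[
w_\pm(x)=\frac{e^{\pm\kappa x}-1}{\pm\kappa},\qquad \Theta_\pm=V+\delta_{w_\pm}V,\qquad \theta=V+\delta_xV .
\]

\begin{lemma}\label{ward}
For every even $A\in\mathfrak A$ we have $(\Theta_+,A)_\kappa=\la\delta_{w_+}A\ra$.
\end{lemma}

\begin{proof}
Let $v(z)=e^{\kappa z}$. The propagator \eqref{prop} is annihilated by
\[
v(z)\partial_z+\tfrac12v'(z)+v(z')\partial_{z'}+\tfrac12v'(z').
\]
By Wick's rule, for $A_1,\dots,A_n\in\mathfrak A$,
\[
\sum_je^{i\kappa\tau_j}\la\T A_1(\tau_1)\cdots(\delta_vA_j)(\tau_j)\cdots A_n(\tau_n)\ra_0=0 .
\]
Applying this to each term of the Dyson series for $\la A\ra$ gives
\begin{equation}\label{w1}
\la\delta_vA\ra=(\delta_vV,A)_\kappa .
\end{equation}
Next, $[H,V]=-i\delta_1V$. An integration by parts in $\tau$ gives
\[
(\delta_1V,A)_\kappa=i\la[A,V]\ra+\kappa(V,A)_\kappa .
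\]
Stationarity of the Gibbs state gives $\la\delta_1A\ra=i\la[A,V]\ra$. Substituting $v=1+\kappa w_+$ in \eqref{w1} and dividing by $\kappa$, we obtain the lemma.
\end{proof}

\begin{lemma}\label{square}
For even self-adjoint $A,B\in\mathfrak A$ we have $\operatorname{Re}\,(A+B,A-B)_\kappa\le(A,A)_0$.
\end{lemma}

\begin{proof}
It suffices to prove this on a ring, for operators with zero expectation. Let $E_m$ be the eigenvalues of $H$ and $p_m$ the Gibbs weights. Put $E=E_m-E_n$ and $\mu_{mn}=(p_n-p_m)/E\ge0$, with $\mu_{mn}=\beta p_m$ if $E=0$. Then $(A,A)_0=\sum\mu_{mn}|A_{mn}|^2$, and
\[
(A+B,A-B)_\kappa=\sum_{m,n}\mu_{mn}\,(A+B)_{mn}\overline{(A-B)_{mn}}\;\frac{1+\zeta}2,\qquad \zeta=\frac{E-i\kappa}{E+i\kappa}.
\]
For complex numbers $a,b$ and $|\zeta|=1$ we have
\[
\operatorname{Re}\big[(a+b)\overline{(a-b)}(1+\zeta)\big]\le|a|^2-|b|^2+|a+b||a-b|\le2|a|^2 .
\]
Summing over $m$ and $n$ proves the lemma.
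\end{proof}

\subsection{Monotonicity and convergence}

\begin{theorem}\label{gthm}
The function $\Si(\beta)+C|\lambda|\beta^{-1/2}$ is non-increasing on $[1,\infty)$. There are $E_*\in\mathbb R$ and $g$, with $|E_*|\le\|V\|$ and $0<g\le2+C|\lambda|$, such that
\[
\lim_{\beta\to\infty}\Si(\beta)=\log g,\qquad \lim_{\beta\to\infty}e^{\beta E_*}Z(\beta)=g .
\]
\end{theorem}

\begin{proof}
Rescale space and time by $e^s$. This shows that $Z(e^s\beta)$ is the partition function at inverse temperature $\beta$ for the interaction $e^se^{s\delta_x}V$. Differentiating in $s$ once and twice, we find
\[
\beta\partial_\beta\log Z=-\beta\la\theta\ra,\qquad (\beta\partial_\beta)^2\log Z=\beta(\theta,\theta)_0-\beta\la\theta+\delta_x\theta\ra .
\]
Hence
\begin{equation}\label{fk}
-\Si'(\beta)=\beta\,\partial_\beta^2\log Z=(\theta,\theta)_0-\la\delta_x\theta\ra .
\end{equation}

On $[-1,1]$ we have $w_\pm=x\pm\kappa x^2/2+O(\kappa^2)$, and the same holds for derivatives. Thus, in norm,
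\[
\delta_{w_+}\Theta_-=\delta_x\theta+\frac\kappa2\big(\delta_{x^2}+[\delta_{x^2},\delta_x]\big)V+O(\lambda\kappa^2).
\]
The term of order $\kappa$ vanishes, because $[\delta_{x^2},\delta_x]=-\delta_{x^2}$. By Lemma \ref{ward}, the real number $b=(\Theta_+,\Theta_-)_\kappa$ satisfies
\begin{equation}\label{b}
b=\la\delta_x\theta\ra+O(\lambda\kappa^2),\qquad |b|\le C|\lambda| .
\end{equation}

Put $\theta_e=(\Theta_++\Theta_-)/2=\theta+O(\lambda\kappa^2)$. Lemma \ref{square} gives $b\le(\theta_e,\theta_e)_0$. The form $(\cdot,\cdot)_0$ is positive on self-adjoint elements and satisfies $(A,A)_0\le\beta\|A\|^2$. Therefore
\[
(\theta,\theta)_0^{1/2}\ge(\theta_e,\theta_e)_0^{1/2}-C|\lambda|\kappa^{3/2} .
\]
Since $b$ is bounded, it follows that $(\theta,\theta)_0\ge b-C|\lambda|\kappa^{3/2}$. Together with \eqref{fk} and \eqref{b} this gives $\Si'(\beta)\le C|\lambda|\beta^{-3/2}$, which is the first assertion. Also $\Si(1)=\log Z(1)+\la\theta\ra\le\log2+C|\lambda|$. So $\Si$ has a limit in $[-\infty,\log2+C|\lambda|]$.

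To bound the limit from below, use $\Tr e^{-2\beta H}\le(\Tr e^{-\beta H})^2$ on a ring with $R/\beta$ large and fixed. The free traces depend only on $R/\beta$. By Lemma \ref{sew} we obtain $Z(2\beta)\le CZ(\beta)^2$. Since $(\beta^{-1}\log Z)'=-\beta^{-2}\Si$, this says that
\[
2\beta\int_\beta^{2\beta}\Si(s)\frac{ds}{s^2}\ge-C .
\]
The left side is an average of $\Si$ over $[\beta,2\beta]$. Hence the limit is finite, and we call it $\log g$. Finally, with $E_*=-\lim\beta^{-1}\log Z$,
\[
\log Z(\beta)+\beta E_*=\beta\int_\beta^\infty\Si(s)\frac{ds}{s^2}\longrightarrow\log g .\qedhere
\]
\end{proof}

No symmetry of $V$ was used here. With constants depending on $V$, the monotonicity and the existence of the limit hold for any finite-dimensional impurity and any even self-adjoint polynomial interaction built from fields with smooth compactly supported test functions.

\section{Low-energy limit}
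\subsection{Limits of the dressed currents}

Put $\sH_R=R(H-E_*)$. For $\beta=\xi R$ we have
\[
\Tr e^{i\tilde Y_0-\xi\sH_R}=e^{\beta E_*}Z_R(\beta,Y)\,\cZ_0(\xi,Y).
\]
By Lemma \ref{sew} and Theorem \ref{gthm}, for each small $\xi$ the trace $\Tr e^{-\xi\sH_R}$ stays bounded as $R\to\infty$. Thus $\sH_R$ is uniformly bounded below, and the number of its eigenvalues below any given level is uniformly bounded. Moreover, all limit points of this trace tend to infinity as $\xi\to0$. So each eigenvalue of $\sH_R$, counted from the bottom, remains bounded.

Take any sequence $R\to\infty$. Choose eigenbases of $\sH_R$ made of $\mathfrak g$-multiplets ordered by energy, and use them to identify all the Hilbert spaces with one space $\cK=\ell^2$. Along a subsequence, each eigenvalue converges and the type of each multiplet stabilizes. Let $\sH$ be the limiting diagonal operator. Below, $\Psi$ and $\Phi$ denote basis vectors, with energies $E_\Psi$ and $E_\Phi$.

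The bound on the trace at $\xi/2$ controls the tail of the trace at $\xi$. Hence the traces converge to
\[
\cZ(\xi,Y)=\Tr_\cK e^{i\tilde Y_0-\xi\sH}.
\]
By \eqref{sew1} and \eqref{entire}, for real admissible $Y$ and $\xi\to0$,
\begin{equation}\label{asym}
\frac{\cZ(\xi,0)}{\cZ_0(\xi,0)}=g+O(e^{-c/\xi}),\qquad \frac{\cZ(\xi,Y)}{\cZ_0(\xi,Y)}=O(1).
\end{equation}

For $X\in\mathfrak g$ let $\partial_X$ be the derivation of $\mathfrak A$ defined by $\partial_X\psi^\sharp_\alpha(u)=[X_0,\psi_\alpha^\sharp(xu)]$ and $\partial_XS^a=0$. By \eqref{loc}, for fixed $n$ and $A\in\mathfrak A$,
\begin{equation}\label{exp}
[\tilde X_n,A]=[\tilde X_0,A]-\frac{in}R\,\partial_XA+O(R^{-2})
\end{equation}
in norm. Apply this to $V$, which commutes with $\tilde X_0$. We obtain
\begin{equation}\label{eom}
[\sH_R,\tilde X_n]=-n(\tilde X_n-O_X)+O(R^{-1}),\qquad O_X=X_{\rm imp}+i\partial_XV\in\mathfrak A .
\end{equation}
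The operator $O_X$ is self-adjoint, and $[\tilde X_0,O_{X'}]=O_{[X,X']}$. It measures the charge held at the impurity. There is no domain problem in \eqref{eom}: all iterated commutators of $H_0$ with $V$ are bounded, so the eigenvectors of $H$ are smooth vectors for $H_0$.

Passing to a further subsequence, we may assume that $O_X$ and $S^a$ converge weakly on $\cK$ to bounded self-adjoint operators $\bar O_X$ and $\bar S^a$.

\begin{lemma}\label{conv}
Along a subsequence, $\tilde X_n\Psi$ converges in norm for all $X$, $n$ and $\Psi$. The limit, again denoted by $\tilde X_n\Psi$, satisfies
\begin{equation}\label{eom2}
(\sH-E_\Psi+n)\tilde X_n\Psi=n\bar O_X\Psi .
\end{equation}
The limit operators obey the first relation in \eqref{km} as quadratic forms on the span of the basis.
\end{lemma}

\begin{proof}
For $n=0$ there is nothing to prove. Fix $n\ge1$. By \eqref{eom}, the vectors $(\sH_R-E_\Psi\pm n)\tilde X_{\pm n}\Psi$ are bounded uniformly in $R$. By \eqref{km},
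\begin{equation}\label{norms}
\|\tilde X_{-n}\Psi\|^2=\|\tilde X_n\Psi\|^2+n(X,X).
\end{equation}
We show that these norms are bounded, by induction on the energy in steps of $1/2$. The part of $\tilde X_n\Psi$ with energy above $E_\Psi-\frac12$ is bounded by $2\|(\sH_R-E_\Psi+n)\tilde X_n\Psi\|$. The rest consists of a bounded number of components $\la\tilde X_{-n}\Phi,\Psi\ra$ with $E_\Phi\le E_\Psi-\frac12$. These are bounded by the induction hypothesis, and there are none at the bottom of the spectrum.

Thus $\tilde X_{\pm n}\Psi$ and $\sH_R\tilde X_{\pm n}\Psi$ are both bounded. It follows that the vectors $\tilde X_{\pm n}\Psi$ are relatively compact in $\cK$. A diagonal argument gives the subsequence, and the relations pass to the limit.
\end{proof}

\subsection{Screening}\label{s42}

\begin{lemma}\label{rep}
For every real $\lambda$ with $|\lambda|\le1$, the limit operators satisfy
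\[
[\bar O_X,\bar O_{X'}]=\bar O_{[X,X']},\qquad [\bar O_X,\bar S^a]=\overline{[X_{\rm imp},S^a]},
\]
where the bar denotes the weak limit.
\end{lemma}

\begin{proof}
Let $A$ be $O_{X'}$ or $S^a$. By \eqref{exp} and Lemma \ref{conv}, for every $n$,
\begin{equation}\label{comm}
\la\tilde X_{-n}\Phi,\bar A\Psi\ra-\la\bar A\Phi,\tilde X_n\Psi\ra=\big\la\Phi,\overline{[\tilde X_0,A]}\,\Psi\big\ra .
\end{equation}
We let $n\to+\infty$. By \eqref{eom2},
\begin{equation}\label{pos}
\tilde X_n\Psi=n(\sH-E_\Psi+n)^{-1}\bar O_X\Psi\longrightarrow\bar O_X\Psi
\end{equation}
in norm. By \eqref{norms} it follows that $\|\tilde X_{-n}\Phi\|^2=O(n)$.

The vectors $\tilde X_{-n}\Phi$ do not converge, so we average them. Fix $w\in C_c^\infty(1,2)$ with $w\ge0$ and $\int w=1$, and put $w_n=N^{-1}w(n/N)$. Let $P_n$ be the spectral projection onto $|\sH-E_\Phi-n|\le1$. By \eqref{eom2},
\[
\sum_nw_n\tilde X_{-n}\Phi=\sum_nw_nP_n\tilde X_{-n}\Phi+K_N(\sH-E_\Phi)\,\bar O_X\Phi,\qquad
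K_N(E)=\sum_{n:\,|n-E|>1}\frac{nw_n}{n-E}.
\]
Each energy belongs to the range of at most three of the $P_n$. So the first sum has squared norm at most $C\sum_nw_n^2\,n=O(1)$. It is supported at energies at least $E_\Phi+N-1$, and hence it tends to zero weakly as $N\to\infty$.

The functions $K_N$ tend to $1$ pointwise, and they are uniformly bounded. To see the latter, write $nw_n=W(n/N)$ with $W(s)=sw(s)$. The bound is immediate if $E$ is at distance more than $N$ from $[N,2N]$. Otherwise, subtract $W(E/N)$ from the numerator for $|n-E|\le3N$. Then use that $W$ is Lipschitz and that $\sum_{1<|n-E|\le3N}(n-E)^{-1}=O(1)$.

Therefore $\sum_nw_n\tilde X_{-n}\Phi\to\bar O_X\Phi$ weakly. Averaging \eqref{comm} with the weights $w_n$ and using \eqref{pos}, we get $[\bar O_X,\bar A]=\overline{[\tilde X_0,A]}$.
\end{proof}

The next lemma uses the sign of $\lambda$. We write $O^a$ and $\partial_a$ for $O_X$ and $\partial_X$ when $X$ is the $a$-th spin generator.

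\begin{lemma}\label{norm}
For $0<\lambda\le1/k$,
\[
\|\bar O^3\|\le\frac12\Big(1-\frac{k\lambda}2\Big)+C\lambda^{5/4}.
\]
For flavor generators $X$ of unit length, $\|\bar O_X\|\le C\lambda$.
\end{lemma}

\begin{proof}
The second assertion is clear from \eqref{eom}. For the first, we have $O^3=S^3+\lambda\sum_bS^b\,i\partial_3s^b$. The operator $i\partial_3s^b$ is the second quantization of
\[
2\pi i\,\big[\,x\boldsymbol\sigma^3/2,\ |f\ra\la f|\,\boldsymbol\sigma^b/2\,\big],
\]
summed over the channels. Let $P_-$ be the projection onto negative momenta on the line. Let $\tilde f$ be the unitary Fourier transform of $f$, which is real. Then
\[
\la f,P_-xf\ra=i\int_{-\infty}^0\tilde f\tilde f'\,dp=\frac i2\tilde f(0)^2=\frac i{4\pi}.
\]
Consequently
\[
\lim_{R\to\infty}\la\Omega,i\partial_3s^b\,\Omega\ra=2\pi\cdot\frac k2\,\delta_{3b}\cdot\big(-2\operatorname{Im}\la f,P_-xf\ra\big)=-\frac k2\,\delta_{3b} .
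\]
So, up to an operator whose norm tends to zero as $R\to\infty$,
\begin{equation}\label{knight}
O^3=\Big(1-\frac{k\lambda}2\Big)S^3+\lambda\sum_bS^b:\!i\partial_3s^b\!:\ .
\end{equation}

Let $\Xi$ be a unit vector in the span of a fixed finite set of basis vectors. Then
\[
\la\Xi,H_0\Xi\ra\le E_*+\|V\|+O(R^{-1})\le C\lambda
\]
for large $R$. Each term of the normal ordered operator in \eqref{knight} has a particle or hole annihilator $c(u)$ on its right, or a creator $c(u)^*$ on its left. Here $u$ is the positive or negative momentum part of $f$ or $xf$. Splitting $u$ at $|p|=\varepsilon$, we get for large $R$
\[
\|c(u)\Xi\|\le C\varepsilon^{1/2}+C\varepsilon^{-1/2}\|H_0^{1/2}\Xi\| .
\]
With $\varepsilon=\lambda^{1/2}$ this is at most $C\lambda^{1/4}$. Hence $|\la\Xi,\bar O^3\Xi\ra|\le\frac12(1-k\lambda/2)+C\lambda^{5/4}$. Such vectors $\Xi$ are dense in the unit sphere, and $\bar O^3$ is self-adjoint.
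\end{proof}

\begin{theorem}\label{screen}
There is $\lambda_0>0$, depending only on $k$ and $f$, such that for $0<\lambda<\lambda_0$ every low-energy limit satisfies $\bar O_X=0$ and $\bar S^a=0$. Moreover,
\begin{equation}\label{dec}
\cK=\bigoplus_{j,l}\cH_j\otimes\cH_l'\otimes\mathscr M_{jl},\qquad \sH=\sL+\bigoplus_{j,l}\mathsf h_{jl},
\end{equation}
where $\mathsf h_{jl}$ acts on the multiplicity space $\mathscr M_{jl}$.
\end{theorem}

\begin{proof}
By Lemma \ref{rep}, the operators $\bar O^a$ form a bounded self-adjoint representation of $\mathfrak{su}(2)$. The spectrum of $\bar O^3$ is therefore contained in $\frac12\mathbb Z$. For small $\lambda>0$, Lemma \ref{norm} gives $\|\bar O^3\|<\frac12$. Hence $\bar O^3=0$ and the representation is zero. The same argument applies to any $\mathfrak{su}(2)$ subalgebra of $\mathfrak{sp}(k)$. Since $\mathfrak{sp}(k)$ is simple, $\bar O_X=0$ for all $X$. The second relation of Lemma \ref{rep} then gives $\bar S^a=0$.

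Now \eqref{eom2} reads $[\sH,\tilde X_n]=-n\tilde X_n$. So the operators $\tilde X_n$ preserve the span of the basis and make it a unitary module as in (a). This gives \eqref{dec}.
\end{proof}

\subsection{Modular constraints}

Let $n_{jl}=\dim\mathscr M_{jl}$.

\begin{proposition}\label{cardy}
Let $0<\lambda<\lambda_0$. Then all $n_{jl}$ are finite and $\sH=\sL$. The matrix $\tilde n=UnU$ is diagonal, with
\begin{equation}\label{diag}
\tilde n_{jj}=\sum_ln_{0l}\frac{U_{lj}}{U_{0j}},\qquad g=\tilde n_{00}=\sum_ln_{0l}D_l .
\end{equation}
\end{proposition}

\begin{proof}
First take $Y=0$. By \eqref{mod}, $\chi_{jl}/\cZ_0=U_{j0}U_{l0}(1+O(e^{-c/\xi}))$ as $\xi\to0$. Hence \eqref{asym} and \eqref{dec} give
\[
\sum_{j,l}U_{j0}U_{l0}\Tr e^{-\xi\mathsf h_{jl}}=g+O(e^{-c/\xi}).
\]
All the coefficients $U_{j0}U_{l0}$ are positive. Letting $\xi\to0$ shows that the $n_{jl}$ are finite and that $\tilde n_{00}=g$. The term of order $\xi^2$ gives $\sum U_{j0}U_{l0}\Tr\mathsf h_{jl}^2=0$, so that $\mathsf h_{jl}=0$.

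Next let $Y$ be real and admissible. By \eqref{mod},
\begin{equation}\label{ratio}
\frac{\cZ(\xi,Y)}{\cZ_0(\xi,Y)}=\frac{\sum_{j,l}\tilde n_{jl}\tilde\chi_{jl}}{\sum_j\tilde\chi_{jj}} .
\end{equation}
By (b), the denominator equals
\[
\prod_{\alpha}\prod_{r>0}\prod_\pm\big(1+e^{-\tilde\xi(r\pm y_\alpha/2\pi)}\big),
\]
which tends to $1$ as $\tilde\xi\to\infty$. In particular, each $\tilde\chi_{jj}$ is bounded. By \eqref{asym}, the sum $F=\sum_{j\ne l}\tilde n_{jl}\tilde\chi_{jl}$ is bounded as well.

Expand $F$ over energies $E$ and $\mathfrak g$-weights $\mu$:
\[
F=\sum_{E,\mu}a_{E,\mu}\,e^{-\tilde\xi(E-\mu(Y)/2\pi)} .
\]
Only finitely many exponents $E-\mu(Y)/2\pi$ lie below any given bound. For $Y$ outside a countable union of hyperplanes they are all distinct. Since $F$ is bounded, we conclude that
\begin{equation}\label{cons}
a_{E,\mu}\ne0\quad\Longrightarrow\quad E\ge\mu(Y)/2\pi .
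\end{equation}
By continuity, this holds for all real $Y$ with $|y_\alpha|\le\pi$.

Suppose that $\tilde n$ is not diagonal. Let $E$ be the smallest value of $h_j+h'_l$ over the pairs $j\ne l$ with $\tilde n_{jl}\ne0$. Among the pairs attaining $E$, choose one whose highest weight $\mu=(j;\,e_1+\dots+e_{2l})$ is maximal. Then $a_{E,\mu}=\tilde n_{jl}\ne0$. Apply \eqref{cons} with $\vartheta=2\pi$, $\varphi_i=0$, and then with $\vartheta=0$, $\varphi_i=\pi$. We get $E\ge\max(j,l)$. On the other hand,
\[
E=l+h_j-h_l=j+h_l'-h_j' .
\]
Since $h$ and $h'$ are strictly increasing, $E<l$ if $j<l$, and $E<j$ if $l<j$. This is a contradiction, so $\tilde n$ is diagonal. The row of $nU=U\tilde n$ with index $0$ is \eqref{diag}.
\end{proof}

\section{Infrared properties}
\subsection{Residual entropy and spectrum}

From now on we take $\lambda_0$ so small that, by Theorem \ref{gthm}, $g<1+\sqrt2$ for $0<\lambda<\lambda_0$.

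\begin{theorem}\label{main}
Let $k\ge2$ and $0<\lambda<\lambda_0$. Then
\[
\lim_{\beta\to\infty}\Si(\beta)=\log\Big(2\cos\frac\pi{k+2}\Big).
\]
For every $m$, the $m$-th eigenvalue of $R(H-E_*)$, counted with multiplicity, converges as $R\to\infty$ to the $m$-th eigenvalue of $\sL$ on
\begin{equation}\label{fusion}
\bigoplus_{|j-l|=1/2}\cH_j\otimes\cH_l' .
\end{equation}
For $k=1$ we have $g\in\{1,2\}$, and the limiting spectrum is that of $g$ copies of \eqref{fusion}.
\end{theorem}

\begin{proof}
Consider any low-energy limit. Since $g>0$, \eqref{diag} shows that $\cK$ contains vectors of integer spin. By Proposition \ref{pf}, the lowest level of integer spin contains a multiplet of spin $0$ and flavor representation $\mathbb C^{2k}$. The operators $\tilde X_n$ with $n>0$ lower the energy and preserve integer spin, so they annihilate this multiplet. It therefore generates a copy of $\cH_0\otimes\cH'_{1/2}$. Thus $n_{0,1/2}\ge1$.

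Let $k\ge2$. Then $D_{1/2}\ge\sqrt2$, and $D_l\ge1$ for all $l$. Since
\[
\sum_ln_{0l}D_l=g<1+\sqrt2,
\]
we must have $n_{0l}=\delta_{l,1/2}$. Hence $g=D_{1/2}$. By \eqref{diag},
\begin{equation}\label{eig}
\tilde n_{jj}=2\cos\frac{\pi(2j+1)}{k+2}.
\end{equation}
These are the eigenvalues of the matrix $1_{\{|j-l|=1/2\}}$ on the columns of $U$. So $n$ equals this matrix.

Let $k=1$. Integer spin goes with odd flavor weights, so $n_{00}=0$. Since $D_{1/2}=1$, we get $g=n_{0,1/2}\in\{1,2\}$. The matrix $\tilde n$ is then $g$ times \eqref{eig}.

In both cases the limit does not depend on the subsequence. Hence the spectrum converges as $R\to\infty$.
\end{proof}

For $k=2$ the four towers in \eqref{fusion} start at the energies $\frac3{16},\frac5{16},\frac{11}{16},\frac{13}{16}$, with degeneracies $2,4,10,12$. The first excitation energy is thus $\frac1{8R}+o(R^{-1})$.

\subsection{Susceptibility and scattering}

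\begin{corollary}\label{obs}
Let $k\ge1$ and $0<\lambda<\lambda_0$. Then
\[
\lim_{\beta\to\infty}\frac{\chi_{\rm imp}(\beta)}\beta=0,\qquad
\lim_{\beta\to\infty}\Gamma(\beta)=\frac{\cos\frac{2\pi}{k+2}}{\cos\frac\pi{k+2}} .
\]
\end{corollary}

\begin{proof}
Let $Y$ be real and admissible, and take $R=\beta/\xi$ with $\xi$ small and fixed. As $\beta\to\infty$, the quantity $e^{\beta E_*}Z_R(\beta,Y)$ tends to the ratio \eqref{ratio}. This ratio tends to $g$ as $\xi\to0$. By \eqref{sew1} we conclude that $Z(\beta,Y)/Z(\beta)\to1$. By \eqref{entire} and Vitali's theorem, the derivatives in $\vartheta$ at $Y=0$ tend to zero. This proves the first assertion.

For $Y=0$ put $t=e^{-\tilde\xi/2}=e^{-2\pi^2/\xi}$. The only excited states of $\mathscr F$ with $\sL<1$ are the $4k$ one-fermion states, and they lie in $\cH_{1/2}\otimes\cH_{1/2}'$. So \eqref{ratio} gives
\[
(1+t)^{4k}\frac{\cZ(\xi,0)}{\cZ_0(\xi,0)}=g+4k\,\tilde n_{\frac12\frac12}\,t+O(t^2).
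\]
Comparing with \eqref{sew2}, we find
\[
\limsup_{\beta\to\infty}\big|\Gamma(\beta)-\tilde n_{\frac12\frac12}/g\big|\le Ct .
\]
Now let $\xi\to0$ and use \eqref{eig}.
\end{proof}

For $k=1$ the amplitude tends to $-1$, which is the phase shift $\pi/2$ of the Kondo effect. For $k\ge2$ its limit has modulus less than $1$. Thus the scattering at the Fermi level does not become elastic, as it would in a Fermi liquid.

\subsection{Comparison with the spin-boson model}

In the infrared regular spin-boson model of \cite{HHL}, the ground state is doubly degenerate without tunneling and unique with it. The proof of uniqueness uses a positivity improving semigroup. In the Kondo model positivity also plays a part, since Proposition \ref{pf} identifies one tower of states. But the number that plays the role of the degeneracy is $g$, and for $k\ge2$ it lies strictly between $1$ and $2$. Its irrational value arises because the low-energy states fill modules of a non-abelian current algebra, whose relative sizes $D_l$ need not be integers.

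Some questions remain. For $k=1$ the bound $g\le2+C\lambda$ leaves room for two asymptotically degenerate screened singlets. We expect that this does not occur; any strict bound $g<2$ would exclude it. Our argument gives no rate of convergence, so it does not yield the Kondo temperature or the predicted power laws of the specific heat. Finally, the smallness of $\lambda$ is used in Lemma \ref{norm} and in the upper bound on $g$, and we do not know whether Theorem \ref{main} holds for all $\lambda>0$.

\end{document}
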